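# The local smoothing conjecture on compact Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local smoothing conjecture for the wave equation on compact Riemannian manifolds in the remaining cases, the even dimensions $n\ge4$. The result holds for all Fourier integral operators with definite cinematic curvature. The proof uses only two bounded derivatives of the metric, and it also gives the optimal gain of almost $1/p$ derivatives for $C^{1,1}$ coefficients in every dimension $n\ge3$. The main new ingredient is an incidence theorem for light rays, proved with entropy.

## 1. Introduction

Let $(\mathcal M,g)$ be a smooth compact Riemannian manifold of dimension $n$, without boundary. Let $u$ solve $\partial_t^2u=\Delta_gu$ with data $(u_0,u_1)$. For $2\le p<\infty$, fixed-time $L^p$ estimates lose $s_p=(n-1)(\frac12-\frac1p)$ derivatives [SSS]. Sogge's local smoothing problem [So] asks for which $p$ one has

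$$\|u\|_{L^p([1,2]\times\mathcal M)}\lesssim\|u_0\|_{W^{s,p}}+\|u_1\|_{W^{s-1,p}}\quad\text{for all }s>s_p-\tfrac1p. \tag{1.1}$$

The gain $1/p$ cannot be improved. Minicozzi and Sogge [MS] constructed manifolds on which (1.1) fails for $p<p_n$, where

$$p_n=2+\frac8{3n-3}\quad(n\text{ odd}),\qquad p_n=2+\frac8{3n-2}\quad(n\text{ even}).$$

The local smoothing conjecture for manifolds asserts (1.1) for all $p\ge p_n$; see [BHS2, GHLW].

**Previous results.**

- Beltran, Hickman and Sogge [BHS1] proved (1.1) for $p\ge2(n+1)/(n-1)$.
- Gao, Liu, Miao and Xi [GLMX], building on Guth, Wang and Zhang [GWZ], proved the conjecture for $n=2$.
- Gan, He, Li and Wu [GHLW] proved it for odd $n$.
- For even $n\ge4$ the best range is $p>2+8/(3n-2-\frac4{n+1})$, due to X. Wang [W], improving [GHLW].
- A proof of the Euclidean conjecture, where the range is $p\ge2n/(n-1)$, was announced in [O]. It is specific to the flat metric and is not used here.
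- For $C^{1,1}$ coefficients, Rozendaal and Schippa [RS] proved sharp $L^p\to L^q$ bounds for certain $q>p$. For $q=p$ their gain is at most $\frac{n-1}{n+1}\cdot\frac1p$.

**New results.**

**Theorem 1.** *Estimate (1.1) holds for all $n\ge3$ and $p_n\le p<\infty$. Together with [GLMX], this proves the conjecture in every dimension.*

By the standard parametrix reduction ([BHS2], [GHLW, §1.2]), Theorem 1 follows from the next result, which was also conjectured. Let

$$\mathcal Ff(t,x)=\int e^{i\phi(t,x,\xi)}b(t,x,\xi)\hat f(\xi)\,d\xi,$$

where $b\in S^0$ is compactly supported in $(t,x)$, and $\phi$ is real, smooth for $\xi\ne0$, and homogeneous of degree one.

**Theorem 2.** *Let $n\ge3$. Suppose that, on the support of $b$, $\det\partial_x\partial_\xi\phi\ne0$ and the cones $\xi\mapsto\partial_{t,x}\phi$ have $n-1$ nonzero principal curvatures of the same sign. Then $\mathcal F:W^{s,p}(\mathbb R^n)\to L^p(\mathbb R^{n+1})$ is bounded for $p_n\le p<\infty$ and $s>s_p-1/p$.*

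**Theorem 3.** *Let $n\ge3$, and let $(g^{ij})$ be real, symmetric, uniformly elliptic and bounded in $C^{1,1}(\mathbb R^n)$. Let $L=-\partial_ig^{ij}\partial_j$ or $L=-\Delta_g$. Suppose that $p_n\le p<\infty$ and $(n+1)(\frac12-\frac1p)\le2$. Then solutions of $\partial_t^2u+Lu=0$ satisfy (1.1) on $[0,1]\times\mathbb R^n$.*

The range in Theorem 3 always contains $p_n$. For $n=3$ it is $10/3\le p<\infty$. We do not treat rough metrics when $n=2$.

**Method.** The only deep external input is Bourgain–Demeter decoupling [BD]. We use the wave packet density and the short-time induction of [GHLW], and the transverse covering idea of [W]. These build on [WW, Wo] and on refined decoupling [GIOW]. We prove the versions we need for rough flows.

The new step is Theorem 3.1. Its proof uses Lipschitz branching functions as in [KS, CPZ], local entropy averages as in [HS], Marstrand's generic projections, and the Fourier argument of Falconer [F] in the high–low form of [GSW].

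**Notation.** Put
$$m=n-1,\qquad Q=n+1,\qquad\beta=\lfloor m/2\rfloor,\qquad p=2+2q.$$
Then $p=p_n$ means $1/q=m-\beta/2$. The frequency is $1/h$, and $\delta=h^{1/2}$. Scales are rounded to powers of two.

We write $A\lessapprox B$ if $A\le C_\varepsilon h^{-\varepsilon}B$ for all $\varepsilon>0$. A function is *negligible* if it is $O(h^N)$ for all $N$, in each Schwartz seminorm in $x$. All sums have $h^{-O(1)}$ terms, and negligible errors are omitted. The *structural constants* are those in the definitions of admissible Hamiltonians, packets and families below.

## 2. Rays and boxes

A real function $a(t,x,\xi)$, homogeneous of degree one in $\xi$, is *admissible* if for $|\xi|=1$

$$|\partial_x^\alpha\partial_\xi^\gamma a|\le C_{\alpha\gamma}\delta^{-(|\alpha|-2)_+},\qquad|\partial_t\partial_\xi^\gamma a|\le C_\gamma,\qquad\partial_\xi^2a\ge c>0\text{ on }\xi^\perp.$$

We work on a short fixed time interval. Bounded intervals are handled by subdivision.

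A *ray* $T$ is a solution $(x_T,\omega_T)$ of $\dot x=a_\xi$, $\dot\omega=-a_x$. The covector is defined up to a positive factor, and we take $|\omega_T|\approx1$. Put $e_T=\omega_T/|\omega_T|$ and

$$\varphi_T(t,x)=\omega_T(t)\cdot(x-x_T(t)),\qquad\rho_T(t,x)=|x-x_T(t)|+|\varphi_T(t,x)|^{1/2}.$$

For two rays write $\mathbf x=x_{T'}-x_T$ and $\mathbf e=e_{T'}-e_T$. For $0<\ell\le1$ define, with all terms evaluated at time $t$,

$$d_{\ell,t}(T,T')=|\mathbf e|+\ell^{-1}|\mathbf x|+\ell^{-1/2}|e_T\cdot\mathbf x|^{1/2}.$$

These are doubling quasi-metrics with uniform constants. Put $d=d_{1,0}$. Hamilton's equations and Euler's identity give

$$|\dot{\mathbf e}|\lesssim|\mathbf e|+|\mathbf x|,\qquad\dot{\mathbf x}=\big[a_\xi(t,x_T,e_{T'})-a_\xi(t,x_T,e_T)\big]+O(|\mathbf x|), \tag{2.1}$$

$$\frac d{dt}\varphi_T(t,x_{T'})=-\big[a(t,x_{T'},\omega_T)-\omega_T\cdot a_\xi(t,x_{T'},e_{T'})\big]+O(|\mathbf x|^2). \tag{2.2}$$

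By convexity, the bracket in (2.1) has size $\approx|\mathbf e|$ and the bracket in (2.2) is $\approx|\mathbf e|^2$. Integration gives (G1) and (G3) below. The definitions give (G2) and (G4).

**(G1)** $d_{\ell,t}\approx d_{\ell,t'}$ when $|t-t'|\le\ell$.

**(G2)** For $z=(t,x)$ one has $d(T,T')\lesssim\rho_T(z)+\rho_{T'}(z)+|\mathbf e(t)|$ and $\rho_{T'}(z)\lesssim\rho_T(z)+d(T,T')$.

**(G3)** If $|\mathbf x|\le\rho$ at two times $t,t'$, then $|\mathbf e|\lesssim\rho/|t-t'|$.

**(G4)** Let $M\ge1$. The rays with $|e_T-e_0|\le\sigma$, $|x_T-x_0|\le\sigma\ell$ and $|e_0\cdot(x_T-x_0)|\le M\sigma^2\ell$ at time $t$ are covered by $O(M)$ balls of $d_{\ell,t}$-radius $\sigma$.

Divide time into intervals $J$ of length $\ell$, with left endpoints $t_J$. For each $J$, partition the set of all rays into cells comparable to $d_{\ell,t_J}$-balls of radius $\sigma$. The product of such a cell with $J$ is a *$(\sigma,\ell)$-box*.

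**(G5) Local model.** Let $\sigma,\ell$ be small, and fix a box and a ray $T_0$ in it. Normalize $\omega_{T_0}(t_J)=e_0$ to be a unit vector. Let $\mathsf H$ be $\partial_\xi^2a(t_J,x_{T_0}(t_J),e_0)$ restricted to $e_0^\perp$, and let $\mathsf P$ project onto $e_0^\perp$. Use the coordinates and direction parameter

$$\Big(\frac{t-t_J}\ell,\ \frac{\mathsf H^{-1/2}\mathsf P(x-x_{T_0}(t))}{\sigma\ell},\ \frac{\varphi_{T_0}(t,x)}{\sigma^2\ell}\Big),\qquad\theta(T)=\frac{\mathsf H^{1/2}\mathsf Pe_T(t_J)}\sigma.$$

By Taylor expansion in (2.1)–(2.2), each ray of the box stays, during $J$, within $O(\sigma+\ell)$ of a line with direction

$$V(\theta)=(1,\theta,-\tfrac12|\theta|^2)\in\mathbb R^{m+2}.$$

Moreover, let $(T,t)$ lie in the box and let $\rho\le1$. The $(\sigma,\rho\ell)$-box of $(T,t)$ and the coordinate $\rho$-cube containing $(t,x_T(t))$ determine each other up to $O(1)$ choices.

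## 3. The incidence theorem

In this section $n$ is even, so $m=2j+1$ and $Q=2j+3$, with $j=\beta$.

**Theorem 3.1.** *Fix $0<\eta_1\le\eta$. Let $\mathbb T$ be a set of $h^{-O(1)}$ rays, with at most $W(\rho/\delta)^Q$ in each $d$-ball of radius $\rho\in[\delta,1]$. Let $h^{-\eta}\delta\le\sigma\le h^{\eta_1}$ and $\Delta=\delta/\sigma$.*

*Let $\mathcal E$ be a set of pairs $(T,J)$, where $T\in\mathbb T$ and $J$ is a grid interval of length $\Delta$. Suppose that each $(\sigma,\Delta)$-box contains either none or at least $N$ of these pairs. Suppose also that*

$$\sum_T\max_I\#\{J\subset I:(T,J)\in\mathcal E\}\le h^{\eta_1}\#\mathcal E, \tag{3.1}$$

*where $I$ ranges over grid intervals of length $h^\eta$. Then, for small $h$ and with $C=C(n)$,*

$$N\,\#\mathcal E\le h^{-C\eta}\,W\Delta^{-j-2}\,\#\mathbb T.$$

### 3.1. Entropy calculus

Consider a sequence of finite probability spaces with $\Delta\to0$, and random variables taking $\Delta^{-O(1)}$ values. In this section $\lessapprox$ allows a factor $\Delta^{-o(1)}$. An event is *typical* if its probability tends to one. For a random vector $X$, let $X_v$ be the grid cube of side $\Delta^v$ containing it.

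Call $Z$ *flat*, with entropy $H(Z)$, if it takes $\lessapprox\Delta^{-H(Z)}$ values, each with probability $\lessapprox\Delta^{H(Z)}$. The realized value then typically has probability $\Delta^{H(Z)+o(1)}$. Thus $H(Z)$ is the limit of the Shannon entropy divided by $\log(1/\Delta)$. To *refine* is to pass to a subsequence and condition on events of probability $\gtrapprox1$.

**(E1)** Refinement preserves flatness and entropy. By dyadic pigeonholing and diagonalization, a refinement makes any countable family of variables flat, together with all its finite tuples. We do this whenever new variables are introduced. Rational scale exponents suffice, by approximation. Shannon's inequalities therefore apply to $H$ and to the associated mutual information $I$.

**(E2)** Given a typical value of $C$, the variable $Z$ is flat for the conditional law, with entropy $H(Z\mid C)$. This follows from Markov's inequality. Passing to this law is called *freezing* $C$.

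**(E3)** Take two copies of the space, conditionally independent given $C$. For variables $Z,Z'$ of the respective copies, the identity $H(Z,Z'\mid C)=H(Z\mid C)+H(Z'\mid C)$ survives refinement. Indeed, $(Z,Z',C)$ is flat with the corresponding entropy once atypical values of $C$ are discarded.

### 3.2. Projections along null directions

**Lemma 3.2.** *Let $T$ be a random variable determining a line with direction $V(\theta)$, and let $X$ be a random point on that line, with $X,\theta$ bounded. Let $S>0$ and $j<\nu\le j+1$. Suppose that*
$$H(\theta_s\mid X_S)\ge\nu s\quad\text{for all small }s>0.$$
*Put $k(u)=H(X_u)$ and $l(u)=H(X_u\mid T)$. Then*
$$k'(u)\ge j+1+2l'(u)$$
*for almost every $u\in(0,S)$ such that $l'(u)>j+1-\nu$.*

**Proof.** *Step 1: choosing a window.* Take a second copy $(T',X',\theta')$, conditionally independent of the first given $X_S$. By hypothesis, $\mathbb P(|\theta-\theta'|\le\Delta^s)\to0$ for each $s>0$. After refinement, $|\theta-\theta'|\gtrapprox1$.

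The function $\iota_s(u)=I(X_u;\theta_s,\theta'_s)$ is nondecreasing, Lipschitz, and at most $2ms$. For almost every $u$, the functions $k$, $l$ and all $\iota_{1/i}$ are differentiable, and Fatou's lemma gives $\liminf_i\iota'_{1/i}(u)=0$. Fix such a $u$ with $\tau:=l'(u)>j+1-\nu$.

Choose $\lambda\in(0,1)$ with $\lambda(\nu-j)>1-\tau$. Then take $\varepsilon$ small, and choose $s$ with $\iota_s'(u)<\varepsilon$. Round $\theta,\theta'$ to the $\Delta^s$-grid. Below, $v$ is any sufficiently small positive number.

Put $Y=\Delta^{-u}(X-\text{centre of }X_u)$. Then $I(Y_v;\theta,\theta'\mid X_u)\le\varepsilon v$. The linear map

$$\pi_\theta(t,y,z)=\big(y-t\theta,\ z+\theta\cdot y-\tfrac12t|\theta|^2\big)$$

has kernel $\mathbb RV(\theta)$. So $(T,X_u)$ determines $\theta$ and, up to $O(\Delta^s)$, also $\pi_\theta Y$. Hence

$$H(Y_v\mid X_u,\theta,(\pi_\theta Y)_v)\ge l(u+v)-l(u)\ge(\tau-\varepsilon)v.$$

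Conditioning on $\theta'$ as well costs at most $\varepsilon v$. The roles of $\theta$ and $\theta'$ can be exchanged. Now freeze $(X_u,\theta')$. Using (E3) for the third inequality, we have

$$H(Y_v)\le(k'(u)+\varepsilon)v,\qquad I(Y_v;\theta)\le\varepsilon v,\qquad H(\theta_v)\ge\nu v, \tag{3.2}$$

$$H(Y_v\mid\theta,(\pi Y)_v)\ge(\tau-2\varepsilon)v\qquad\text{for }\pi=\pi_\theta,\ \pi_{\theta'}. \tag{3.3}$$

*Step 2: two projections.* The vector $\pi_{\theta'}V(\theta)=(\theta-\theta',-\frac12|\theta-\theta'|^2)$ is parallel to $(\zeta,1)$, where
$$\zeta=-2(\theta-\theta')/|\theta-\theta'|^2.$$
This inversion is bi-Lipschitz with constant $\lessapprox1$. So the law of $\zeta$ gives mass $\lessapprox r^\nu$ to balls of radius $r=\Delta^v$.

Let $G:\mathbb R^m\to\mathbb R^{j+1}$ be a matrix with independent entries uniform in $[-1,1]$. Then $\mathbb P_G(|G\xi|\le r)\lesssim(r/|\xi|)^{j+1}$. For an independent copy $\tilde\zeta$, summation over dyadic distances gives
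$$\mathbb E_G\,\mathbb P(|G\zeta-G\tilde\zeta|\le r)\lessapprox r^\nu.$$
Fix $G$ for which this bound holds at all the dyadic radii in question, and put $w=G\zeta$. After refinement, $H(w_v)\ge\nu v$.

Define
$$Z=(Z^1,Z^2)=(G\oplus1)\pi_{\theta'}Y\in\mathbb R^{j+1}\times\mathbb R,\qquad U=Z^1-wZ^2.$$
Given $\theta$, the following dependences are linear, with norms $\lessapprox1$:

- $Z$ is a function of $\pi_{\theta'}Y$.
- $U$ is a function of $Z$, and also a function of $\pi_\theta Y$.
- $Y$ is a function of $(Z,\pi_\theta Y)$.

Thus (3.3) gives

$$\begin{aligned}H(Y_v\mid\theta)&\ge H(Z_v\mid\theta)+(\tau-2\varepsilon)v,\\H(Z_v\mid\theta)&\ge H(U_v\mid\theta)+(\tau-2\varepsilon)v.\end{aligned} \tag{3.4}$$

*Step 3: $U$ has almost full entropy.* Put $D(v)=(j+1)v-H(U_v\mid\theta)$. We claim that

$$D(v)\le D(\lambda v)+\varepsilon v. \tag{3.5}$$

Let $r=\Delta^v$ and $r_1=\Delta^{\lambda v}$. Let $\mu$ be the law of $Z$ mollified at scale $r$, and put $\mu_w(y)=\int\mu(y+wt,t)\,dt$. By flatness and (3.4),
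$$\|\mu\|_2^2\lessapprox\Delta^{H(Z_v)-(j+2)v}\le\Delta^{-D(v)-(1-\tau+2\varepsilon)v}.$$

Split $\mu_w=\mu_w^{\rm lo}+\mu_w^{\rm hi}$ smoothly at frequency $1/r_1$. Since $\mu$ has bounded support,
$$|\hat\mu_w(\xi)|^2=|\hat\mu(\xi,-w\cdot\xi)|^2\lesssim\int|\hat\mu(\xi,\omega)|^2\langle\omega+w\cdot\xi\rangle^{-2}\,d\omega.$$
We have $|w|\lessapprox1$. Covering by $r_1$-balls shows that $w$ lies in a given slab of width $r_1$ with probability $\lessapprox r_1^{\nu-j}$. Hence
$$\mathbb E_\theta\|\mu_w^{\rm hi}\|_2^2\lessapprox r_1^{\nu-j}\|\mu\|_2^2.$$

Let $A_\theta$ be a $\Delta^{-o(1)}r$-neighbourhood of the values that $U$ takes, given $\theta$, on a typical event. By (E2), this event can be chosen so that:

- $|A_\theta|\lessapprox\Delta^{D(v)}$;
- $A_\theta$ has density $\lessapprox\Delta^{D(v)-D(\lambda v)}$ in every $r_1$-cube;
- the realized values satisfy $\mathbb P(Z_v\mid\theta)\lessapprox\Delta^{-\varepsilon v}\mathbb P(Z_v)$, by (3.2).

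The third property gives the first inequality below. The other two bound the low and high parts:

$$\Delta^{\varepsilon v}\lessapprox\mathbb E_\theta\int_{A_\theta}\mu_w\lessapprox\Delta^{D(v)-D(\lambda v)}+\Delta^{[\lambda(\nu-j)-(1-\tau+2\varepsilon)]v/2}.$$

For small $\varepsilon$ the last term is at most $\Delta^{2\varepsilon v}$. This proves (3.5).

Iteration gives $D(v)\le\varepsilon v/(1-\lambda)$. With (3.2) and (3.4) we obtain $k'(u)\ge j+1+2\tau-O(\varepsilon)$. Let $\varepsilon\to0$. ∎

### 3.3. Proof of Theorem 3.1

Take a sequence of counterexamples. Passing to a subsequence, write $[A]=\lim\log A/\log(1/\Delta)$, and put $b_1=[h^{-\eta}]\in(0,1]$. Choose $(T,J)$ uniformly from $\mathcal E$, and let $t=t_J$.

For $\alpha,b\ge0$ with $\alpha+b\le1$, let $\Pi_{\alpha,b}$ be the $(\sigma\Delta^\alpha,\Delta^b)$-box containing $(T,t)$. Define

$$\gamma(b)=H(t_b\mid T),\qquad f(\alpha,b)=H(\Pi_{\alpha,b})-\gamma(b),$$
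$$F(b)=\min_{0\le\alpha\le1-b}\big(f(\alpha,b)-Q\alpha\big).$$

These functions are Lipschitz, with constants depending only on $n$.

The ball condition gives $H(T)\le f(\alpha,0)+[W]+Q(1-\alpha)$, so $F(0)\ge H(T)-[W]-Q$. We have $[\#\mathcal E]=H(T)+\gamma(1)$, and at most $\#\mathcal E/N$ boxes $\Pi_{0,1}$ occur. Hence $F(1)\le H(T)-[N]$ and $\gamma(1)\ge[\#\mathcal E/\#\mathbb T]$. It therefore suffices to prove

$$F(1)-F(0)\ge j+1+\gamma(1)-Cb_1. \tag{3.6}$$

Let $\Sigma$ be the support of the measure $d\gamma$. If $\gamma(b_1)=0$, then given a typical $T$ only $\lessapprox1$ intervals $I$ occur, contradicting (3.1). So $b_*:=\min\Sigma\le b_1$.

**Claim A.** *If $b\in\Sigma$ and $b'>b$, then $F(b')-F(b)\ge(j+1)(b'-b)$.*

This is a version of Bourgain's bush argument. By continuity we may assume that $b>0$ and $\gamma(b+\varepsilon)>\gamma(b)$ for all small $\varepsilon>0$, because such points are dense in $\Sigma$. Put $s=b'-b$ and fix $\alpha\le1-b'$.

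Take two times $t,t'$, conditionally independent given $(T,t_b)$. Typically $|t-t'|\gtrapprox\Delta^b$. Let $P,P'$ be the two corresponding boxes $\Pi_{\alpha,b'}$. Each determines $\Pi_{\alpha,b}$ up to $O(1)$ choices, so
$$H(P,P')\le2H(\Pi_{\alpha,b'})-H(\Pi_{\alpha,b}).$$

By (G3), the pair $(P,P')$ determines $e_T$ to within $\lessapprox\sigma\Delta^{\alpha+s}$. By (G4), it determines $\Pi_{\alpha+s,b}$ up to $\lessapprox\Delta^{-s}$ choices. This last box is a function of $(T,t_b)$, so
$$\begin{aligned}H(P,P')+s&\ge H(\Pi_{\alpha+s,b})+H(P,P'\mid T,t_b)\\&=H(\Pi_{\alpha+s,b})+2\gamma(b')-2\gamma(b).\end{aligned}$$
Together these give $2f(\alpha,b')\ge f(\alpha,b)+f(\alpha+s,b)-s$. Hence $2F(b')\ge2F(b)+(Q-1)s$, as claimed.

**Claim B.** *For almost every $b$ with $\gamma'(b)>0$, one has $F'(b)\ge j+1+\gamma'(b)$.*

Let $b\in(0,1)$ be a point of differentiability of $F$ and a Lebesgue point of $\gamma'$. Put $\tau=\gamma'(b)\in(0,1]$, and suppose that $\Gamma:=F'(b)<j+1+\tau$. Choose
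$$j+1-\tau<\nu<\min(j+1,\ 2j+2-\Gamma).$$
Let $\alpha$ attain the minimum defining $F(b)$.

For small $S$, use the model (G5) in the box $\Pi_{\alpha,b-S}$. Its error is $O(\Delta^S)$, because $\sigma\le h^{\eta_1}$ and $b>0$. Let $X$ be the point at time $t$ on the model line of $T$. Given this box, $X_u$ is equivalent to $\Pi_{\alpha,b-S+u}$ for $0\le u\le S$.

For $s\le S$, (G4) shows that $(\Pi_{\alpha,b},\theta_s)$ determines $\Pi_{\alpha+s,b-s}$ up to $O(\Delta^{-s})$ choices. Thus
$$H(\Pi_{\alpha,b},\theta_s)+s\ge H(\Pi_{\alpha+s,b-s},t_b)\ge f(\alpha+s,b-s)+\gamma(b).$$
By the choice of $\alpha$, for small $s$,
$$H(\theta_s\mid\Pi_{\alpha,b})\ge F(b-s)-F(b)+(Q-1)s\ge\nu s.$$

Freeze $\Pi_{\alpha,b-S}$ and apply Lemma 3.2. Here $l'(u)=\gamma'(b-S+u)$. Since $k'\ge0$ and $b$ is a Lebesgue point,
$$k(S)\ge(j+1+2\tau)S-o(S)\qquad(S\to0).$$
On the other hand, the choice of $\alpha$ gives
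$$\begin{aligned}k(S)&=H(\Pi_{\alpha,b})-H(\Pi_{\alpha,b-S})\\&\le F(b)-F(b-S)+\gamma(b)-\gamma(b-S)=(\Gamma+\tau)S+o(S).\end{aligned}$$
This contradicts $\Gamma<j+1+\tau$ and proves Claim B.

Put $\Psi(b)=F(b)-(j+1)b$. By Claim A, the increment of $\Psi$ across each component of $[b_*,1]\setminus\Sigma$ is nonnegative. By Claims A and B, $\Psi'\ge\gamma'$ almost everywhere on $\Sigma$. Hence $\Psi(1)-\Psi(b_*)\ge\gamma(1)$, which gives (3.6). ∎

## 4. Wave packets

From now on $n\ge3$ has either parity. Let $A=a(t,x,D)\chi(hD)$, in the Kohn–Nirenberg quantization. Here $\chi\in C_c^\infty(\mathbb R^n\setminus0)$ is real and equals one on a sufficiently large annulus.

A *molecule* at $(x_0,\omega)$ is a function
$$\int e^{ir\omega\cdot(x-x_0)/h}\,G\big(r,(x-x_0)/\delta\big)\,dr,$$
where $G$ lies in a fixed bounded subset of the Schwartz class and is supported in $C^{-1}\le r\le C$. A *packet* $u_T$ is a solution of $(D_t+A)u=0$ that at each time is a molecule at $(x_T(t),\omega_T(t))$.

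The next lemma follows the ideas of [Sm, KT].

**Lemma 4.1.** *A solution which is a molecule at one time is a packet.*

**Proof.** Fix $r$ and insert $e^{ir\varphi_T/h}G(t,r,Y)$, with $Y=(x-x_T)/\delta$, into the equation. By Hamilton's equations and homogeneity, it becomes $(D_t+b(t,r,Y,D_Y))G=0$. Here $b(t,r,Y,\zeta)$ is
$$h^{-1}(\chi a)(t,x_T+\delta Y,r\omega_T+\delta\zeta)$$
minus its first-order Taylor polynomial at $(Y,\zeta)=0$.

By admissibility, all $(Y,\zeta)$-derivatives of $\partial_r^kb$ of order at least two are bounded. Since $b$ is real, the Calderón–Vaillancourt theorem shows that $b(Y,D)-b(Y,D)^*$ is bounded on $L^2$. Since $b$ vanishes to second order at the origin, its commutator with a monomial in $Y,D_Y$ is a sum of bounded operators times monomials of no higher degree.

Gronwall's inequality now bounds all Schwartz seminorms in $Y$. Derivatives in $r$ are handled inductively by Duhamel's formula. The support in $r$ does not change. ∎

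A packet satisfies $|u_T|\lesssim_N(1+\rho_T/\delta)^{-N}$ and $\|u_T(t)\|_2^2\lesssim\delta^Q$. Its spatial Fourier transform is negligible unless $|\xi|\approx1/h$ and $\angle(\xi,e_T(t))\lessapprox\delta$. In particular, enlarging $\chi$ has a negligible effect.

A *family* is a $c\delta$-separated set $\mathbb T$ of rays with $|x_T|\le h^{-C}$. For $u=\sum_{\mathbb T}c_Tu_T$ define the energy and the density

$$E=\delta^Q\sum_T|c_T|^2,\qquad W=\sup_{T_0,\ \delta\le\rho\le1}(\delta/\rho)^Q\sum_{d(T,T_0)\le\rho}|c_T|^2.$$

By (G2), two packets have negligible inner product unless $d(T,T')\lessapprox\delta$. Also, only $\lessapprox\delta^{-m}$ packets matter at any point. Therefore

$$\|u(t)\|_2^2\lessapprox E,\qquad\|u\|_\infty^2\lessapprox h^{-m}W. \tag{4.1}$$

We also use the standard frame [Sm]. Take a smooth quadratic partition of unity on $|\xi|\approx1/h$ into sectors of aperture $\delta$, and expand in Fourier series on each sector. Every $f$ with spectrum in this annulus is then $\sum c_T\phi_T$, with $c_T=\delta^{-Q}\langle f,\phi_T\rangle$. The $\phi_T$ are molecules up to negligible errors, and their centres are $c\delta$-separated. Bessel's inequality gives

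$$E\lesssim\|f\|_2^2,\qquad W\lessapprox\|f\|_\infty^2. \tag{4.2}$$

For the second bound, note that the molecules in a $\rho$-ball are negligible outside a set of measure $\lessapprox\rho^Q$.

**Theorem 4.2.** *For $n\ge3$, $p=2+2q\ge p_n$, and any admissible Hamiltonian,*
$$\int_0^1\!\!\int|u|^p\lessapprox h^{1-mq}\,W^qE.$$

Note that $h^{1-mq}=h^{-p(s_p-1/p)}$. We prove this theorem in Section 6.

## 5. Decoupling and flux for rough flows

Fix small $0<\eta_1\le\eta$ and put $\Lambda=h^{-\eta}$. Exponents $C$ in $\Lambda^C$ depend only on $n$. The *plank* of $T$ is $\tilde T=\{\rho_T\le\Lambda\delta\}$. For $B\subset\mathbb T$ write $u_B=\sum_{T\in B}u_T$.

Given a positive power $K$ of $1/h$, we use nested partitions of $\mathbb T$ into *cells* at the scales $\sigma=K^{-i}$. A cell has $d$-diameter $O(\sigma)$, and a ball of radius $L\sigma$, $L\ge1$, meets $O(L^C)$ cells. To construct them, take maximal separated sets and attach each point to a nearest point of the preceding generation.

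### 5.1. Comparison with constant coefficients

Fix a ray $T_0$, a time $t_0$, and $h^{-c}\delta\le\sigma\le h^c$ for some $c>0$. Put $\ell_0=h/\sigma^2$. Choose a Lipschitz family of matrices $\mathsf M(t)$, with bounded inverses and last row $\omega_{T_0}(t)$. Define coordinates $(s,y)$ by

$$t=t_0+\ell_0s,\qquad\mathsf M(t)(x-x_{T_0}(t))=(hy'/\sigma,\ hy_n). \tag{5.1}$$

**Lemma 5.1.** *Let $v(s,y)$ be a sum of packets along rays at distance $O(\sigma)$ from $T_0$. Up to negligible errors, $v(s,\cdot)$ has spectrum in $\{|\zeta'|\lesssim1,\ \zeta_n\approx1\}$, and*
$$|(D_s+b_0(D))v|\lesssim_N(\varrho+\varrho^2)\,\big(|v(s)|*\langle\cdot\rangle^{-N}\big),\qquad\varrho=\ell_0(|s|+|y|).$$
*On this frequency set the real symbol $b_0$ satisfies $b_0=\mathsf Q(\zeta')/\zeta_n+O(\sigma)$ and $\partial_{\zeta_n}b_0\approx-|\zeta'|^2$, where $\mathsf Q$ is a uniformly positive definite quadratic form.*

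**Proof.** The statement on the spectrum follows from Section 4. The affine change $Z=\mathsf M(x-x_{T_0})$ transforms the Hamiltonian exactly into
$$\tilde a(t,Z,\xi)=a(t,x_{T_0}+\mathsf M^{-1}Z,\mathsf M^{\mathsf t}\xi)+(\dot{\mathsf M}\mathsf M^{-1}Z-\mathsf M\dot x_{T_0})\cdot\xi.$$
By Hamilton's equations, $\tilde a$ vanishes to second order on $\{Z=0,\ \xi'=0,\ \xi_n>0\}$. So for $|\xi'|\lesssim\sigma$ and $\xi_n\approx1$,
$$\tilde a(t,Z,\xi)-\tilde a(t_0,0,\xi)=O(|Z|^2+\sigma|Z|+\sigma^2|t-t_0|).$$
The same bound holds after applying powers of $\sigma\partial_{\xi'}$ and $\partial_{\xi_n}$.

In the coordinates (5.1) the symbol is $\sigma^{-2}\tilde a(t,Z,\sigma\zeta',\zeta_n)$. Let $b_0$ be its value at $(s,y)=0$. The difference and all its $\zeta$-derivatives are $O(\varrho+\varrho^2)$, which gives the kernel bound. The properties of $b_0$ follow from homogeneity, convexity and Taylor's formula. ∎

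### 5.2. Refined decoupling

Put $\bar p=2+4/m$. We use the following theorem of [BD]. Suppose that the functions $V_i$ have spectra in the $O(1/R)$-neighbourhoods of boundedly overlapping sectors, of aperture $O(R^{-1/2})$, of the truncated light cone in $\mathbb R^{n+1}$. Then
$$\Big\|\sum V_i\Big\|_{\bar p}\lesssim_\varepsilon R^\varepsilon\Big(\sum\|V_i\|_{\bar p}^2\Big)^{1/2}.$$

**Lemma 5.2.** *If each point of $X$ lies in at most $M$ planks of $\mathbb T$, where $M\ge1$, then*
$$\int_X|u_{\mathbb T}|^{\bar p}\lessapprox\Lambda^CM^{2/m}\delta^Q\#\mathbb T.$$

**Proof.** Put $R=\Lambda^{1/2}$, and use cells with scale ratio $R^{1/2}$. With $N$ large, define
$$w_T=(1+\rho_T/(R\delta))^{-N}+h^N,\qquad w_B=\sum_{T\in B}w_T,$$
$$\mathcal J(\sigma)=\sum_{B\text{ of scale }\sigma}\int|u_B|^{\bar p}w_B^{-2/m}.$$
On $X$ we have $w_B\le2M$. Only $\Lambda^C$ cells of scale $1/R$ matter at any point. So the integral to be bounded is $\lesssim\Lambda^CM^{2/m}\mathcal J(1/R)$.

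At scales $\sigma\le R^{C_0}\delta$ each cell contains at most $\Lambda^C$ rays, and so $\mathcal J(\sigma)\lesssim\Lambda^C\delta^Q\#\mathbb T$. There are $O(1/\eta)$ scales. It therefore suffices to prove
$$\mathcal J(\sigma)\lessapprox\mathcal J(\sigma R^{-1/2})\qquad\text{for }R^{C_0}\delta\le\sigma\le1/R,$$
with $C_0=C_0(n)$ large. The time interval may grow by $o(1)$ at each step, which is harmless.

Fix a cell $B$ and a ray $T_B\in B$. For $z_0=(t_0,x_0)$ with $\rho_{T_B}(z_0)\lesssim\sigma$, let $T_{z_0}$ be the ray through $z_0$ with direction $e_{T_B}(t_0)$. Let $\Omega(z_0,L)$ be the set $|s|+|y|\le L$ in the coordinates (5.1) for this ray. We need two properties, valid for $1\le L\lesssim R^2$.

First, $z\in\Omega(z_0,L)$ implies $z_0\in\Omega(z,CL)$. Indeed, membership means, up to constants, that $|t-t_0|\lesssim L\ell_0$ and $d_{L\ell_0,t}(T_z,T_{z_0})\lesssim\sigma$. This condition is symmetric by (G1).

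Second, for $T\in B$, (2.1)–(2.2) show that $\varphi_T$ varies by $O(Lh)$ on $\Omega(z_0,L)$, and $x-x_T$ by $O(Lh/\sigma)$. Thus $w_T$ is constant there up to a bounded factor.

Consider the children $B'$ of $B$ that are not negligible on $\Omega(z_0,CR^2)$. Each contains a ray with $\rho_T(z_0)\lesssim R\delta$. By (G2), at $s=0$ their spectra lie in boundedly overlapping sectors of aperture $O(R^{-1/2})$.

Let $V_{B'}$ solve $(D_s+b_0(D))V=0$ with the same data as $u_{B'}$ at $s=0$. The frequency-localized kernel of $e^{-isb_0(D)}$ is bounded, and decays rapidly outside $|y|\le C|s|$. Lemma 5.1 and Duhamel's formula give, for $R\le L\le R^2$,
$$\|u_{B'}-V_{B'}\|_{L^{\bar p}(\Omega(z_0,L))}\lesssim\ell_0R^C\|u_{B'}\|_{L^{\bar p}(\Omega(z_0,CL))}.$$
Since $\ell_0\le R^{-2C_0}$, these errors can be summed over $B'$ by Cauchy–Schwarz without loss.

The graph of $b_0$ is within $O(1/R)$ of a linear image of the light cone. Apply [BD] to the $V_{B'}$, multiplied by a Schwartz cutoff at scale $R$ with spectrum in the ball of radius $1/R$. This gives
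$$\|u_B\|_{L^{\bar p}(\Omega(z_0,R))}^2\lesssim_\varepsilon R^\varepsilon\sum_{B'}\|u_{B'}\|^2_{L^{\bar p}(\Omega(z_0,R^{1+\varepsilon}))}.$$
Hölder's inequality, the identity $w_B=\sum w_{B'}$, and the second property yield
$$\int_{\Omega(z_0,R)}|u_B|^{\bar p}w_B^{-2/m}\lesssim_\varepsilon R^{C\varepsilon}\sum_{B'}\int_{\Omega(z_0,R^{1+\varepsilon})}|u_{B'}|^{\bar p}w_{B'}^{-2/m}.$$
Integrate in $z_0$, use the first property, and sum over $B$. ∎

### 5.3. Transverse pairs

Call $B_1,B_2\subset\mathbb T$ a *transverse pair at scale $\sigma$* if:

- $\Lambda^3\delta\le\sigma\le h^{\eta_1}$;
- $B_1\cup B_2$ has diameter $O(\sigma)$;
- $d(B_1,B_2)\ge\sigma/\Lambda$.

Put $\Delta=\delta/\sigma$. By (G2), a plank of $B_1$ meets a plank of $B_2$ only at an angle $\gtrsim\sigma/\Lambda$.

**Lemma 5.3 (flux).** *For $T_0\in B_2$ and any time interval $I$,*
$$\int_{\tilde T_0\cap\{t\in I\}}|u_{B_1}|^2\lessapprox\Lambda^C\Delta^2\delta^Q\,\#\{T\in B_1:\tilde T\text{ meets }\tilde T_0\text{ during }I\}.$$

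**Proof.** Cut $I$ along the grid of length $\Delta$. On each piece $J$, keep only the packets whose planks meet $\tilde T_0$ during $J$, and call their sum $v$. By (G3), each packet is kept $O(\Lambda^2)$ times.

Use (5.1) with $t_0\in J$, so that $\ell_0=\Delta^2$. During $J$ we have $|s|\le1/\Delta$, and $v$ is negligible outside $|y|\lesssim\Lambda/\Delta$. By Lemma 5.1,
$$\|(D_s+b_0(D))v\|_{L^1_sL^2_y}\lesssim\Lambda\sup_s\|v(s)\|_2.$$
The spectrum of $v$ lies in $|\zeta'|\gtrsim1/\Lambda$, where $-\partial_{\zeta_n}b_0\gtrsim\Lambda^{-2}$. For $f$ with such a spectrum, the substitution $\zeta_n\mapsto b_0(\zeta)$ and Plancherel's theorem give
$$\sup_{y_n}\|e^{-isb_0(D)}f\|_{L^2_{s,y'}}\lesssim\Lambda\|f\|_2.$$

Since $\tilde T_0\subset\{|y_n|\le\Lambda^2\}$, Duhamel's formula gives, in the original variables,
$$\int_{\tilde T_0\cap\{t\in J\}}|v|^2\lesssim\Lambda^C\ell_0\sup_t\|v(t)\|_2^2.$$
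Apply (4.1) and sum over $J$. ∎

The next lemma, a form of Wolff's light cone argument [Wo], is needed only for odd $n$.

**Lemma 5.4.** *Fix $z_0=(t_0,x_0)$ and $T'\in B_1$. At most $O(\Lambda^C)$ planks of $B_2$ contain $z_0$ and meet $\tilde T'$ at a time $t$ with $|t-t_0|\ge1/\Lambda$.*

**Proof.** Let $T_1,T_2$ be two such rays, with meeting times $t_1,t_2$. It suffices to show that $d(T_1,T_2)\lesssim\Lambda^4\delta$ whenever $\tau:=|t_1-t_2|\le\Lambda^{-5}$.

The positions of $T_1,T_2$ differ by $O(\Lambda\delta+\sigma\tau)$ at both $t_0$ and $t_2$. By (G3) and (G2),
$$d(T_1,T_2)\lesssim\rho:=\Lambda^2\delta+\Lambda\sigma\tau.$$
By (G2) again, $\psi(t)=\varphi_{T_1}(t,x_{T'}(t))$ is $O(\rho^2+\Lambda\sigma\delta)$ at $t_1$ and $t_2$. Between these times, (2.2) gives $-\psi'\gtrsim\sigma^2/\Lambda^2$. Hence
$$\tau\sigma^2\Lambda^{-2}\lesssim\Lambda^2\sigma^2\tau^2+\Lambda\sigma\delta.$$
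The first term on the right can be absorbed. So $\sigma\tau\lesssim\Lambda^3\delta$, and $\rho\lesssim\Lambda^4\delta$. ∎

## 6. Proof of Theorem 4.2

By the $L^\infty$ bound in (4.1), it suffices to treat $p=p_n$. Then
$$\mathcal A:=h^{1-mq}W^q=(\delta^{-\beta}W)^q.$$
Let $\kappa\ge0$ be the infimum of the exponents for which the theorem holds with an extra factor $h^{-\kappa}$, for every choice of structural constants. By (4.1), $\kappa\le1$.

Suppose that $\kappa>0$. Choose $\eta\ll\kappa$ and $\eta_1\ll\eta\kappa$, and put $K=h^{-\eta_1}$. After dyadic pigeonholing and normalization, we may assume that all $c_T=1$. In particular $W\ge1$.

**Step 1: short time intervals.** For any $B\subset\mathbb T$ and any interval $I=[t_0,t_0+\ell]$ with $\ell=1/\Lambda$, we claim

$$\int_I\!\int|u_B|^p\lessapprox(\Lambda h)^{-\kappa}\mathcal A\,\delta^Q\#B. \tag{6.1}$$

The Hamiltonian $a(t_0+\ell t,\ell x,\xi)$ is admissible for $h'=h/\ell$. Expand $u_B(t_0,\ell\,\cdot)$ in the frame for $h'$, and evolve by Lemma 4.1. The new energy satisfies $E'\lessapprox\ell^{-n}\delta^Q\#B$.

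To bound the new density, take a ball of radius $\rho\ge\delta\ell^{-1/2}$. In the original variables its molecules have directions within $\lessapprox\rho$ of some $e_0$. They are negligible outside a set
$$|x-x_0|\lessapprox\rho\ell,\qquad|e_0\cdot(x-x_0)|\lessapprox\rho^2\ell.$$
So $u_T$ interacts with them only if $|e_T(t_0)-e_0|\lessapprox\rho$ and $\rho_T(t_0,x_0)\lessapprox\rho\ell^{1/2}$.

By (G2), these rays lie in $\lessapprox\ell^{-m/2}$ balls of radius $\rho\ell^{1/2}\ge\delta$. Their total energy is $\lessapprox W\ell\rho^Q$. After dilation, Bessel's inequality gives $W'\lessapprox\ell^{-m}W$.

By the definition of $\kappa$, the left side of (6.1) is
$$\lessapprox\ell^{n+1}(h/\ell)^{1-mq-\kappa}(\ell^{-m}W)^q\,\ell^{-n}\delta^Q\#B.$$
This equals the right side.

**Step 2: reduction to transverse pairs.** Use cells with scale ratio $K$. For a cell $B$ of scale $\sigma$, comparison with the largest child gives the pointwise bound
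$$|u_B|\lesssim\max_{B'}|u_{B'}|+K^C\max_{B_1,B_2}\min(|u_{B_1}|,|u_{B_2}|).$$
Here $B',B_1,B_2$ are children of $B$, and $d(B_1,B_2)\ge\sigma/K$.

Start at scale $1/K$, where only $K^C$ cells matter at any point. Iterate until the scale is below $\Lambda^3\delta$, where cells contain at most $\Lambda^C$ rays. This takes a bounded number of steps and gives

$$\iint|u|^p\lesssim\Lambda^CE+K^C\sum_{(B_1,B_2)}\iint\min(|u_{B_1}|,|u_{B_2}|)^p. \tag{6.2}$$

The pairs are transverse, and each ray occurs in $O(K^C)$ of them.

Fix one pair, at scale $\sigma$, and put $E_0=\delta^Q(\#B_1+\#B_2)$. By (4.1), the region where the minimum is at most one contributes $\lessapprox E_0$. For dyadic $1\le\alpha\le h^{-C}$, put $X=\{|u_{B_1}|\ge\alpha,\ |u_{B_2}|\ge\alpha\}$. We will prove

$$\alpha^p|X|\lessapprox\big(K(\Lambda h)^{-\kappa}+\Lambda^C\big)\mathcal AE_0. \tag{6.3}$$

With (6.2), this gives $\kappa\le\max(\kappa-\eta\kappa+C\eta_1,\ C\eta)$, which is the desired contradiction.

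**Step 3: deleting intervals.** From each ray of $B_1\cup B_2$ we will delete $\lessapprox K$ grid intervals $I$ of length $1/\Lambda$. Let $u_i^*$ be $u_{B_i}$ with each packet set to zero on its deleted intervals. Let $\mu^*(z)$ count the remaining planks of $B_2$ that contain $z$. Put
$$X^*=\{z\in X:|u_1^*|\ge\alpha/2,\ |u_2^*|\ge\alpha/2\}.$$
Applying (6.1) to the packets deleted on each $I$ gives
$$\alpha^p|X\setminus X^*|\lessapprox K(\Lambda h)^{-\kappa}\mathcal AE_0.$$

On $X^*$ we have $\mu^*\ge1$. For dyadic $M\ge1$ put
$$\lambda=\alpha^2\,|X^*\cap\{M\le\mu^*<2M\}|/E_0.$$
By (4.1), $\lambda\lessapprox1$. Lemma 5.2, applied to $u_2^*$ on each $I$, gives

$$\alpha^2\lambda^{m/2}\lessapprox\Lambda^CM. \tag{6.4}$$

We will choose the deleted intervals so that, for all $M$,

$$M\lambda^\vartheta\lessapprox\Lambda^C\delta^{-\beta}W,\qquad\vartheta=\begin{cases}1,&n\text{ even},\\1/2,&n\text{ odd}.\end{cases} \tag{6.5}$$

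For even $n\ge4$ we have $m/2+1\le(3m+1)/4=1/q$. For odd $n\ge3$ we have $(m+1)/2\le3m/4=1/q$. So (6.4) and (6.5) imply $\lambda\alpha^{2q}\lessapprox\Lambda^C\mathcal A$. Summing over $M$ proves (6.3). It remains to arrange (6.5).

**Step 4: even $n$.** Consider the remaining pairs $(T,J)$ with $T\in B_1\cup B_2$ and $|J|=\Delta$. Let $N(P)$ be their number in the $(\sigma,\Delta)$-box $P$. For dyadic $N$, let $\mathcal E_N$ consist of those lying in boxes with $N(P)\ge N$.

As long as some $\mathcal E_N$ violates (3.1), delete from each ray an interval attaining the maximum there. This multiplies $\#\mathcal E_N$ by at most $1-1/K$, and it enlarges no other $\mathcal E_{N'}$. So the process stops after $\lessapprox K$ rounds. Theorem 3.1 then gives
$$\sum_PN(P)^2\lesssim\sum_NN\,\#\mathcal E_N\lessapprox\Lambda^CW\Delta^{-\beta-2}(\#B_1+\#B_2).$$

If two of these planks meet during $J$, their $d_{\Delta,t_J}$-distance is $O(\Lambda\sigma)$. Consider the triples $(T_1,T_2,I)$, with $T_i\in B_i$, whose remaining planks meet during $I$. By Cauchy–Schwarz, their number is $\lesssim\Lambda^C\sum_PN(P)^2$. Applying Lemma 5.3 on each $I$ to the remaining rays, we get
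$$M\lambda E_0\lesssim\iint|u_1^*|^2\mu^*\lessapprox\Lambda^C\Delta^2\delta^Q\sum_PN(P)^2\lessapprox\Lambda^CW\Delta^{-\beta}E_0.$$
Since $\Delta\ge\delta$, this proves (6.5).

**Step 5: odd $n$.** Here we delete only from $B_2$. Put $X_M=X\cap\{\mu^*\ge M\}$. Let $Y_T$ be the intersection of $X_M$ with the remaining part of $\tilde T$, and put
$$S_M=\sum_{T\in B_2}|Y_T|\ge M|X_M|.$$
If $S_M\le h^{C_1}$, with $C_1$ large, then (6.5) is trivial for this $M$.

As long as some $M$ has $S_M>h^{C_1}$ and
$$\sum_T\max_I|Y_T\cap\{t\in I\}|>S_M/10,$$
delete the maximizing intervals. This multiplies $S_M$ by at most $9/10$ and increases no other $S_{M'}$. The process stops after $\lessapprox1$ rounds.

Now suppose that $S_M>h^{C_1}$. Call two points *far apart* if their times differ by at least $1/\Lambda$. The stopping condition and Cauchy–Schwarz give
$$\sum_T\big|\{(z_0,z)\in Y_T^2\text{ far apart}\}\big|\ge\sum_T\Big(|Y_T|-3\max_I|Y_T\cap\{t\in I\}|\Big)_+^2\gtrsim\frac{S_M^2}{\#B_2}.$$

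For fixed $z_0\in X_M$, use $|u_{B_1}|\ge\alpha$ on $X$, together with Lemmas 5.3 and 5.4:
$$\sum_{T\in B_2:\,z_0\in\tilde T}|\{z\in Y_T\text{ far from }z_0\}|\lessapprox\Lambda^C\alpha^{-2}\Delta^2\delta^Q\#B_1.$$
Integrate in $z_0$ and use $\#B_1\lesssim W\Delta^{-Q}$. This gives
$$\alpha^2M^2|X_M|\lessapprox\Lambda^CW\Delta^{-m}E_0.$$
Since $m=2\beta$ and $W\ge1$, (6.5) follows. Theorem 4.2 is proved. ∎

## 7. Proofs of the main theorems

In both proofs we reduce to data in a bounded set and treat one dyadic frequency $1/h$. It is then enough to show that the solution with frequency-localized data $f$ satisfies

$$\iint|u|^p\lessapprox h^{1-mq}\|f\|_\infty^{2q}\|f\|_2^2. \tag{7.1}$$

To see this, split $f$ according to the dyadic size of $|f|$, and apply a slightly wider frequency projection to each piece. By Bernstein's inequality only $O(\log(1/h))$ sizes matter. So (7.1) yields $\|u\|_p\lessapprox h^{-(s_p-1/p)}\|f\|_p$, which can be summed over $h$.

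### 7.1. Theorems 1 and 2

The kernel of $\mathcal F$ at high frequencies decays rapidly outside a bounded set, so we may localize $f$. After a partition of unity, the support of $b$ is small in $(t,x,\xi/|\xi|)$. Near it,
$$\partial_t\phi+a(t,x,\partial_x\phi)=0$$
for a smooth homogeneous $a$. The curvature hypothesis says that $\partial_\xi^2a$ is definite on $\xi^\perp$. Reversing time if necessary, it is positive.

We extend $a$ to an admissible Hamiltonian. At a base point, choose a quadratic norm plus a linear function with the same 2-jet in $\xi$. Glue the two on a cap of small radius $r$ and a spacetime ball of radius $r^3$. This changes the Hessian by $O(r)$.

For the frame element centred at $(y,e)$, the equations
$$\partial_\xi\phi(t,x_T,e)=y,\qquad\omega_T=\partial_x\phi(t,x_T,e)$$
define a ray. At each time, the image of this element under $\mathcal F$ is a molecule at $(x_T,\omega_T)$, up to a negligible error. Indeed, write $\xi=re/h+\zeta/\delta$ with $\zeta\perp e$, and $x=x_T+\delta Y$. The phase is $r\varphi_T/h$ plus a function whose derivatives in $(r,Y,\zeta)$ are polynomially bounded in $Y$. Integration by parts in $\zeta$ and $r$ gives rapid decay in $Y$.

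The map $(y,e)\mapsto(x_T,e_T)$ is a contact diffeomorphism, so it is bi-Lipschitz for $d$. Hence (4.2) persists for the image molecules.

By the eikonal equation, $(D_t+A)\mathcal Ff=\mathcal F_1f$ up to a negligible error. Here $\mathcal F_1$ has the same phase and an amplitude of order zero, so it also maps frame elements to molecules. Since $\mathcal Ff$ vanishes at early times, Duhamel's formula and Lemma 4.1 express it as an integral of time-truncated packet sums satisfying (4.2). Theorem 4.2 and Minkowski's inequality give (7.1). This proves Theorem 2, and hence Theorem 1. ∎

### 7.2. Theorem 3

Finite speed of propagation reduces the problem to data supported in a unit ball, as in [RS, §3.1]. For a dyadic piece $f$ we then have $\|f\|_2\lesssim\|f\|_p$, up to negligible tails.

**Reduction to a half-wave equation.** Put $a=(g^{ij}\xi_i\xi_j)^{1/2}$. The symbol of $L$ is $a^2+l$, where $l$ has degree one and Lipschitz coefficients. Put
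$$c=(l+ia_\xi\cdot a_x)/(2a).$$
Let a subscript $\lambda$ denote smooth truncation to $x$-frequencies $\lesssim\lambda$. With $\lambda=h^{-3/4}$, define
$$\mathcal B=(a_\lambda+c_{1/\delta})(x,D)\chi(hD).$$

If $v$ has spectrum well inside the annulus where $\chi(h\xi)=1$, then

$$\|(L-\mathcal B^2)v\|_{H^r}\lesssim h^{-1/2-r}\|v\|_2,\qquad-\tfrac12\le r\le1. \tag{7.2}$$

Indeed, by the composition formula and the choice of $c$, the error symbol is
$$O(h^{-2}\lambda^{-2}+h^{-1}\delta+1)=O(h^{-1/2}),$$
as are its $h^{-1}\partial_\xi$-derivatives. Only its part at $x$-frequencies $\gtrsim1/h$ can produce output frequencies not comparable to $1/h$. That part is $O(1)$, with $x$-gradient $O(1/h)$. This gives (7.2).

We check below that $e^{-it\mathcal B}f$ keeps the required spectrum. Put
$$\gamma=n(\tfrac12-\tfrac1p)=s_p-\tfrac1p+\tfrac12\in(\tfrac12,2).$$
The wave equation for $L$ satisfies energy estimates in $H^\gamma\times H^{\gamma-1}$, by the spectral theorem and $\operatorname{Dom}L=H^2$. For data $(f,0)$, Sobolev embedding and (7.2) give
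$$\|u(t)-\cos(t\mathcal B)f\|_p\lesssim h^{1/2-\gamma}\|f\|_2\lesssim h^{-(s_p-1/p)}\|f\|_p.$$

For data $(0,f)$, compare $u$ in the same way with $\sin(t\mathcal B)\tilde f$, where $\tilde f=(1/a)_\lambda(x,D)f$. Here $\|\tilde f\|_p\lesssim h\|f\|_p$ and $\|\mathcal B\tilde f-f\|_2\lesssim h\|f\|_2$. It remains to prove (7.1) for $e^{-it\mathcal B}f$ on $|t|\le1$.

**Scattering by the rough part.** The Hamiltonian $a_{1/\delta}$ is admissible. Let $A$ be its operator, and put $S(t)=e^{-itA}$. Write
$$\mathcal B=A+\sum_\sigma R_\sigma,\qquad\sigma\text{ dyadic},\quad\delta\le\sigma\le h^{1/4}.$$
Here $R_\delta$ has symbol $c_{1/\delta}\chi(h\xi)$, and for $\sigma>\delta$ the symbol of $R_\sigma$ is $(a_{\sigma/h}-a_{\sigma/(2h)})\chi(h\xi)$. The $C^{1,1}$ bound gives
$$\|R_\sigma\|_{L^2\to L^2}\lesssim(\delta/\sigma)^2.$$

Up to negligible errors, $R_\sigma$ moves $x$ by $\lessapprox h$ and $h\xi$ by $O(\sigma)$. Put $\tilde R_\sigma(t)=S(-t)R_\sigma S(t)$. By Lemma 4.1 and (G2), this operator has *range* $\lessapprox\sigma$: its matrix entries between frame elements at greater $d$-distance are negligible.

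It also moves $h\xi$ by only $\lessapprox\sigma$. This holds because the proof of Lemma 4.1, with $r$ fixed, shows that $S(t)$ transports states of width $\delta$ in $(x,h\xi)$ along the Hamiltonian flow, which is Lipschitz.

Expand $S(-t)e^{-it\mathcal B}$ in its Dyson series in the $\tilde R_\sigma$. The terms of order $k$ have total norm at most $C^k/k!$, so we may discard those with $k>\log(1/h)$. The remaining products move $h\xi$ by $o(1)$. This verifies the assertion about the spectrum.

Group the products by the largest $\sigma$ that occurs. This gives
$$S(-t)e^{-it\mathcal B}f=f+\sum_\sigma\int_0^tV_\sigma(s)f\,ds,$$
where $V_\sigma(s)$ has norm $O((\delta/\sigma)^2)$ and range $\lessapprox\sigma$.

By (4.2), the energy of $V_\sigma(s)f$ in a ball of radius $\rho\ge\delta$ is $\lessapprox(\delta/\sigma)^4\max(\rho,\sigma)^Q\|f\|_\infty^2$. Its total energy is $\lesssim(\delta/\sigma)^4\|f\|_2^2$. So for this function
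$$W^qE\lessapprox(\delta/\sigma)^{4+4q-Qq}\|f\|_\infty^{2q}\|f\|_2^2.$$
The exponent is nonnegative exactly when $Q(\frac12-\frac1p)\le2$. Apply Theorem 4.2 to $S(t)f$ and to each $S(t)V_\sigma(s)f$. Integrating in $s$ and summing over $\sigma$ gives (7.1). ∎
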